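\documentclass[12pt,notitlepage,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\DHH}{\Delta_{\He^n}}
\newcommand{\nh}{\nabla_{\He^n}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dive}{\operatorname{div}}
\newenvironment{pf}{\noindent{\bf Proof.}\enspace}{\hfill$\Box$\medskip}
\newenvironment{pfn}[1]{\noindent{\bf Proof of {#1}.\enspace}}{\hfill$\Box$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{\Large\textbf{A priori estimates and Liouville theorems\\
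for the Kohn Laplacian\\ in presence of a boundary}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize
\begin{abstract}
\noindent We prove the Gidas--Spruck a priori estimate on the Heisenberg group, in the whole
subcritical range, for every domain whose boundary is convex in the sense of contact topology.
This class contains all smooth convex domains and, in $\He^1$, a generic smooth domain. We also
prove the Liouville theorem in non-vertical half-spaces, up to and including the exponent of the
Webster curvature equation, with no assumption at infinity. In vertical half-spaces we find
bounded positive solutions for a supercritical exponent, which have no Euclidean counterpart.
\end{abstract}
}

\section{Introduction}

This paper is concerned with positive solutions of problems modelled on
\begin{equation}\label{eq:main}
-\DHH u=K(\xi)\,u^p\quad\text{in }\Om\subseteq\He^n,\qquad u=0\quad\text{on }\de\Om .
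\end{equation}
Here $\DHH$ is the Kohn Laplacian, $Q=2n+2$ and $1<p\le p_S=\frac{Q+2}{Q-2}$. When $p=p_S$, the
equation prescribes the Webster scalar curvature of a conformal contact form. Our main results are
Theorems \ref{t:apriori} and \ref{t:liouville}. They are complemented by Theorems
\ref{t:vertical} and \ref{t:nodal}.

The basic question about \eqref{eq:main} is where compactness can be lost. In their work on the
Webster curvature problem, Felli and Uguzzoni \cite{FU} recover it by means of cylindrical
symmetry. Without symmetry one has to classify the possible blow-up limits, and this has now been
done in the interior. For $K\equiv1$ and $\Om=\He^n$, Ma and Ou \cite{MO} proved that there are no
positive solutions if $p<p_S$. For $p=p_S$, all positive solutions are the bubbles of Jerison and
Lee \cite{JL}. This is due to Catino, Li, Monticelli and Roncoroni \cite{CLMR} for $n=1$ and to
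J.~Li \cite{Li} for $n\ge2$; see \cite{Li} for related and independent work. Interior blow-up for
variable $K$ is analysed in \cite{QTW}.

Much less is known at the boundary. In $\R^N$, Gidas and Spruck \cite{GS} obtained a priori
estimates for all subcritical exponents from a Liouville theorem in the half-space, which they
proved by moving planes. On $\He^n$ that method has been used only for symmetric solutions
\cite{BP}. The half-space theorems and a priori estimates of Birindelli, Capuzzo Dolcetta and
Cutr\`{\i} \cite{BCC1,BCC2} do not go beyond the exponent $Q/(Q-2)$. The non-existence theorems of
Lanconelli and Uguzzoni \cite{LU,U} concern $p=p_S$, but require finite energy. Ma and Ou point to
the Dirichlet problem as a natural application of their theorem. To our knowledge, however, an a
priori estimate in the whole subcritical range was not available even for a ball.

Our aim is to obtain such estimates without a Liouville theorem for the limit domains. We use a
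\emph{contact} vector field which points out of $\Om$. Hypersurfaces admitting a transversal
contact field are the convex hypersurfaces of Giroux \cite{Gi}. The flow of such a field changes
the horizontal Dirichlet integral at a bounded rate. This gives an inequality of Rellich type,
$\cF\le C(1+\mathcal E)$, where $\mathcal E$ is the energy and $\cF$ is the squared $L^2$ norm of
the flux of $u$ through $\de\Om$. Conversely, positivity and the interior theory show that a
boundary layer of width $\e$ carries energy at most $C(\e\cF+1)$. Hence
$\mathcal E\le C\e\,\mathcal E+C_\e$, and the estimate follows.

Two points require care. First, solutions are in general only H\"older continuous at
characteristic points \cite{J}. We therefore prove the Rellich inequality by a comparison of
energies which needs no boundary regularity. Secondly, for $p=p_S$ a bubble can carry a fixed
amount of energy and almost no flux. We remove its contribution by deforming the contact field
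into an infinitesimal translation near the bubble.

The idea of deriving a priori estimates from a Rellich--Pohozaev identity goes back to de
Figueiredo, Lions and Nussbaum \cite{FLN}, who controlled the boundary by moving planes. Such
identities were introduced on $\He^n$ by Garofalo and Lanconelli \cite{GL}. Our interior estimates
follow \cite{PQS} and the blow-up analysis of Schoen and Y.~Y.~Li \cite{YL}.

We do not treat all smooth domains, and the Liouville problem in vertical half-spaces for
$p\le p_S$ is not settled here. Theorem \ref{t:vertical} shows that the latter problem is
different in nature from the Euclidean one.

\section{Notation and main results}

We write $\xi=(z,t)=(x,y,t)$ for the points of $\He^n=\C^n\times\R$, with the group law
\[
(x,y,t)\circ(x',y',t')=(x+x',\,y+y',\,t+t'+2x'\cdot y-2x\cdot y')
\]
and the dilations $\delta_\la(z,t)=(\la z,\la^2t)$. We set
\[
X_j=\de_{x_j}+2y_j\de_t,\qquad Y_j=\de_{y_j}-2x_j\de_t,\qquad T=\de_t,
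\]
$\nh=(X_1,\dots,Y_n)$ and $\DHH=\sum_j(X_j^2+Y_j^2)$. The matrix of second horizontal derivatives
is $\nh^2$, and $\nabla$ is the Euclidean gradient. Distances and balls $B_r(\xi)$ refer to the
left-invariant metric given by $\rho(\xi)=(|z|^4+t^2)^{1/4}$. We put $B_r=B_r(0)$ and
$d(\xi)=\dist(\xi,\de\Om)$. The space $S^1_0(\Om)$ is the completion of $C_0^\infty(\Om)$ in the
norm $\|\nh u\|_2$.

A vector field is \emph{contact} if its flow preserves the span of the $X_j,Y_j$. These fields are
exactly those of the form
\begin{equation}\label{eq:V}
V_\eta=\eta\,T+\frac14\sum_{j=1}^n\big(X_j\eta\;Y_j-Y_j\eta\;X_j\big),
\end{equation}
with $\eta$ a smooth function, called the Hamiltonian (see \cite{KR}). Since $[X_j,Y_j]=-4T$, the
commutators $[X_j,V_\eta]$ and $[Y_j,V_\eta]$ are horizontal, and
\begin{equation}\label{eq:comm}
|[X_j,V_\eta]|+|[Y_j,V_\eta]|+|\dive V_\eta|\le C_n|\nh^2\eta| .
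\end{equation}
We call a smooth bounded domain $\Om$ \emph{contact convex} if there is $\eta\in C_0^\infty(\He^n)$
such that $V_\eta\cdot N>0$ on $\de\Om$, where $N$ is the Euclidean outer normal. Hamiltonians can
be cut off and their sign can be changed. So this means that each component of $\de\Om$ is convex
in the sense of \cite{Gi}.

We shall use the following two results on the equation $-\DHH u=u^p$ in $\He^n$.
\begin{itemize}
\item[(L1)] If $1<p<p_S$, there is no positive solution \cite{MO}.
\item[(L2)] If $p=p_S$, every positive solution is obtained by a left translation and a scaling
$u\mapsto\la^nu\circ\delta_\la$ from
\[
U(z,t)=\big((1+\kappa|z|^2)^2+\kappa^2t^2\big)^{-n/2},\qquad\kappa=(2n)^{-2}
\]
(see \cite{CLMR,Li}).
\end{itemize}
Statement (L2) is needed only for the case $p=p_S$ of Theorem \ref{t:liouville}. We also use
freely the linear theory of $\DHH$: interior estimates, the Harnack inequality, the strong maximum
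principle, and the theorems of Liouville and B\^ocher for nonnegative harmonic functions
\cite{BLU,CDG,F}.

Our first result is the Heisenberg counterpart of the estimate of Gidas and Spruck.

\begin{thm}\label{t:apriori}
Let $\Om\subset\He^n$ be contact convex and let $1<p<p_S$. Assume that
$f\in C^1(\ov\Om\times[0,\infty))$ satisfies $|\nabla_\xi f(\xi,s)|\le M(1+s^p)$ for some $M$, and
that
\[
\lim_{s\to\infty}s^{-p}f(\xi,s)=K(\xi)>0\qquad\text{uniformly in }\ov\Om .
\]
Then there is $C=C(\Om,f)$ such that every positive weak solution $u\in S^1_0(\Om)$ of
$-\DHH u=f(\xi,u)$ satisfies $\|u\|_{L^\infty(\Om)}\le C$.
\end{thm}

\begin{rem}\label{r:examples}
No condition is imposed on the characteristic set. Contact convexity is preserved by contact
diffeomorphisms and by $C^1$-small perturbations of $\de\Om$. It holds in the following cases.
\begin{enumerate}
\item Every smooth bounded domain which is convex in the Euclidean sense is contact convex (Lemma
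\ref{l:convex}). This covers Euclidean and Kor\'anyi balls.
\item Every smooth bounded domain which is strictly starshaped with respect to the dilations
$\delta_\la$ is contact convex, since $V_{2t}$ generates the dilations.
\item For $n=1$, contact convex domains are open and dense in the $C^\infty$ topology \cite{Gi}.
Thus Theorem \ref{t:apriori} holds for a generic smooth bounded domain of $\He^1$, of arbitrary
topology.
\item For $n\ge2$, convex hypersurfaces are $C^0$-dense \cite{HH}, although not $C^2$-dense
\cite{Ch}.
\end{enumerate}
\end{rem}

The same method gives Liouville theorems. Given a real quadratic form $q$ on $\R^{2n}$, let
\[
\Pi_q=\{t>q(z)\},\qquad A_qz=z+\tfrac12\big(\nabla_yq,-\nabla_xq\big).
\]
The sets $\Pi_q$ are the blow-up limits of smooth domains at characteristic points. The linear
field $A_qz$ is the characteristic vector field of $\de\Pi_q$.

\begin{thm}\label{t:liouville}
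Let $1<p\le p_S$, and assume that all the eigenvalues of $A_q$ have positive real part. If
$u\in C^2(\Pi_q)\cap C(\ov{\Pi_q})$ is nonnegative and
\[
-\DHH u=u^p\quad\text{in }\Pi_q,\qquad u=0\quad\text{on }\de\Pi_q,
\]
then $u\equiv0$.
\end{thm}

\begin{rem}
If $q$ is semidefinite, the spectrum of $A_q-I$ is purely imaginary. So the theorem applies to
$\{t>a|z|^2\}$ for every $a\in\R$. By left translations and the symmetry $(x,y,t)\mapsto(y,x,-t)$,
it applies to every half-space whose boundary is not parallel to the $t$-axis. No boundedness,
decay, symmetry or finiteness of the energy is assumed.
\end{rem}

In a Euclidean half-space there is no bounded positive solution for any $p>1$ \cite{D,CLZ}. This
is false on $\He^n$.

\begin{thm}\label{t:vertical}
Let $p=\frac{Q+1}{Q-3}$. Then $-\DHH u=u^p$ has a bounded positive solution in $\{x_1>0\}$ which
is continuous up to $\{x_1=0\}$ and vanishes there.
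\end{thm}

\begin{rem}
We have $V_\eta x_1=-\frac14Y_1\eta$. If $\eta$ has compact support, this function has mean zero
on every integral line of $Y_1$. Hence no compactly supported contact field points weakly out of
$\{x_1>0\}$ unless it is tangent to the boundary. The solution of Theorem \ref{t:vertical} is
invariant under a group of translations along such a line.
\end{rem}

Our last result returns to the Webster curvature problem, for a curvature which changes sign. It
shows that the nodal set causes no loss of compactness of its own. In the Riemannian case,
estimates near the nodal set were obtained by Chen and Li \cite{CL} by moving planes.

\begin{thm}\label{t:nodal}
Let $K\in C^\infty(\He^n)$. Assume that $D=\{K>0\}$ is contact convex, that $\nabla K\ne0$ on
$\de D$, and that $K<0$ outside $\ov D$. Then there is $\delta>0$ with the following property.
Every family of positive solutions of $-\DHH u=Ku^{p_S}$ in $\He^n$ which is bounded in
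$L^{p_S+1}(\{K\ge\delta\})$ is uniformly bounded in a neighbourhood of $\de D$.
\end{thm}

\section{Proof of Theorem \ref{t:apriori}}\label{s:apriori}

The first two subsections are local and will be used again in Section \ref{s:half}. Let
$\Om=\{\varphi<0\}$ be a possibly unbounded domain, with $\varphi$ smooth and $\nabla\varphi\neq0$
on $\{\varphi=0\}$. Let $p>1$ and $f\in C^1(\ov\Om\times[0,\infty))$, with
\begin{equation}\label{eq:growth}
-M\le f(\xi,s)\le M(1+s^p),\qquad F(\xi,s):=\int_0^sf(\xi,s')\,ds' .
\end{equation}
Let $u$ be a positive weak solution of $-\DHH u=f(\xi,u)$ in $\Om$, extended by zero outside. We
assume that $u$ is locally bounded in $\He^n$ and that $\chi u\in S^1_0(\Om)$ for all
$\chi\in C_0^\infty(\He^n)$. All points considered lie in a fixed bounded set. Constants may depend
on this set and on $n,p,M,\varphi$, but not on $u$.

Test the equation with $\phi\min\{u/\e,1\}$, where $0\le\phi\in C_0^\infty(\He^n)$, and let
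$\e\to0$. We find that
\begin{equation}\label{eq:mu}
\int\phi\,d\mu:=\int_\Om f(\xi,u)\,\phi-\int_\Om\nh u\cdot\nh\phi
\end{equation}
defines a nonnegative Radon measure $\mu$, supported on $\de\Om$. By approximation, \eqref{eq:mu}
holds for all Lipschitz $\phi$ with compact support. With $dS$ the Euclidean area on $\de\Om$, we
put
\[
d\sigma=\frac{|\nh\varphi|^2}{|\nabla\varphi|}\,dS,\qquad e(u)=|\nh u|^2+u^{p+1}.
\]
For an open set $A\subseteq\He^n$ we define
\[
\cF(A)=\sup\Big\{\Big(\int g\,d\mu\Big)^2:\ g\in C_0^\infty(A),\ \int g^2\,d\sigma\le1\Big\}.
\]
If $u$ is smooth up to the boundary, then $\cF(A)$ equals the integral of
$|\nh u|^2|\nabla\varphi|$ over $A\cap\de\Om$. We shall not use this fact.

\subsection{A Rellich inequality}

\begin{lem}\label{l:rellich}
Let $\eta\in C_0^\infty(\He^n)$ and $V=V_\eta$. Assume that $V\varphi\ge0$ on $\de\Om$ and that
$V\varphi\ge1$ on $A\cap\de\Om$. Then
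\[
\cF(A)\le C_n\int_\Om\Big[|\nh^2\eta|\big(|\nh u|^2+|F(\xi,u)|\big)
+|V\cdot\nabla_\xi F(\xi,u)|\Big].
\]
\end{lem}

\begin{pf}
Fix $g\in C_0^\infty(A)$ and let $\Phi_h$ be the flow of $V$. We integrate over a ball containing
the supports of $\eta$ and $g$; this ball is invariant under $\Phi_h$. For small $h>0$ set
\[
\phi_h=g\,\big(\tfrac h2-|\varphi|\big)_+,\qquad w_h=(u+\phi_h)\circ\Phi_h .
\]
Since $V\varphi\ge0$ on $\de\Om$, we have $\Phi_{-h}(\Om)\subseteq\Om$. On the support of $\phi_h$
we have $\varphi\circ\Phi_{-h}\le\frac h2-h+o(h)<0$. As $\Phi_h$ is a contact diffeomorphism, it
follows that $w_h-u\in S^1_0(\Om)$. Testing the equation with this function gives
\begin{equation}\label{eq:compare}
\int_\Om f(\xi,u)(w_h-u)=\int\nh u\cdot\nh(w_h-u)
\le\frac12\int\big(|\nh w_h|^2-|\nh u|^2\big).
\end{equation}
We expand both sides as $h\to0^+$, with $u,\eta,g$ fixed.

By \eqref{eq:comm} and a change of variables,
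\[
\int|\nh w_h|^2\le\int\big(1+C_nh|\nh^2\eta|+O(h^2)\big)\,|\nh(u+\phi_h)|^2 .
\]
We have $\|\phi_h\|_1=O(h^2)$. Hence the coarea formula and \eqref{eq:mu} give
\[
\int|\nh\phi_h|^2=h\int g^2\,d\sigma+o(h),\qquad
\int\nh u\cdot\nh\phi_h=-\frac h2\int g\,d\mu+O(h^2).
\]
So the right-hand side of \eqref{eq:compare} is at most
\[
\frac h2\Big(-\int g\,d\mu+\int g^2\,d\sigma+C_n\int|\nh^2\eta|\,|\nh u|^2\Big)+o(h).
\]

For the left-hand side we need
\begin{equation}\label{eq:half}
\|u\circ\Phi_h-u\|_2^2=o(h).
\end{equation}
By the subelliptic estimate \cite{RS}, $u$ belongs locally to the Euclidean space $H^{1/2}$.
Interpolation between $L^2$ and $H^1$ gives $\|v\circ\Phi_h-v\|_2^2\le Ch\|v\|^2_{H^{1/2}}$. For
smooth $v$ the left-hand side is $O(h^2)$, so \eqref{eq:half} follows by density. Since $f$ is
locally Lipschitz and $u$ is locally bounded, we obtain
\begin{align*}
\int_\Om f(\xi,u)(w_h-u)&=\int_\Om\big(F(\xi,u\circ\Phi_h)-F(\xi,u)\big)+o(h)\\
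&=-h\int_\Om\big(V\cdot\nabla_\xi F+F\dive V\big)+o(h).
\end{align*}
In the last step we changed variables and used $F(\xi,0)=0$.

Let $I$ be the integral in the statement. We have shown that
$\int g\,d\mu\le\int g^2d\sigma+C_nI$. Replacing $g$ by $\la g$ and optimizing in $\la\in\R$
completes the proof.
\end{pf}

\subsection{The energy of a boundary layer}

\begin{lem}\label{l:hopf}
For $\xi\in\de\Om$ and $0<r\le1$ we have $\sigma(B_r(\xi))\le Cr^{Q-1}$ and
\begin{equation}\label{eq:hopf}
r^{-Q}\int_{B_r(\xi)}u\le C\big(r^{2-Q}\mu(B_{4r}(\xi))+r^2\sup f_-\big).
\end{equation}
\end{lem}

\begin{pf}
Let $\chi\ge0$ be a cut-off function for $B_r(\xi)$, supported in $B_{2r}(\xi)$, with
$|\nh\chi|\le C/r$. By the divergence theorem,
\[
\int\chi\,d\sigma=\int_\Om\big(\nh\chi\cdot\nh\varphi+\chi\DHH\varphi\big)\le Cr^{Q-1}.
\]

Next let $m=r|\nh\varphi(\xi)|+r^2|T\varphi(\xi)|$, so that $m\ge cr^2$. The function
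$\zeta\mapsto\varphi(\xi\circ\delta_r\zeta)/m$ vanishes at $0$, where its Euclidean gradient has
length at least $1/2$. Its Euclidean Hessian is bounded on $B_1$ by $Cr^2/m\le C$. It is therefore
positive on a ball of fixed radius contained in $B_1$. Hence $B_r(\xi)\setminus\ov\Om$ contains a
ball $B_{cr}(\zeta_0)$.

Translate $\zeta_0$ to the origin and dilate so that $r=1$. Let $\rho_1=\rho$, and let $\rho_2$ be
the distance from the point $x=\frac c4e_1$, $y=0$, $t=0$. Consider
\[
\psi=L\sum_{i=1,2}\big(\rho_i^{2-Q}-(5/2)^{2-Q}\big)_+^3,
\]
modified inside $B_{c/2}$ so as to be nonnegative and of class $C^2$. Its support lies in $B_3$.
Each $\rho_i^{2-Q}$ is harmonic away from its pole. Moreover $\nh\rho_1$ and $\nh\rho_2$ vanish on
two different vertical lines. Thus, for $L$ large, $\DHH\psi\ge0$ outside $B_c$ and
$\DHH\psi\ge1$ on $B_2\setminus B_c$. Since $u=0$ on $B_c$, formula \eqref{eq:mu} yields
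\[
\int_{B_2}u\le\int u\,\DHH\psi=\int\psi\,d\mu-\int_\Om f\psi\le C\big(\mu(B_3)+\sup f_-\big).
\]
Scaling back gives \eqref{eq:hopf}.
\end{pf}

Given $0<\delta\le\frac12$, we say that $\xi\in\Om$ is \emph{$\delta$-regular} if
\[
u\le\big(\delta d(\xi)\big)^{-\frac2{p-1}}\qquad\text{on }B_{\delta d(\xi)}(\xi).
\]
Set $\gamma=2(p+1)/(p-1)$.

\begin{pro}\label{p:layer}
Let $E$ be a measurable set of $\delta$-regular points and let $0<\e\le\frac1{10}$. Let $A$ be an
open set which contains $B_{10\e}(\xi)$ for every $\xi\in E$ with $d(\xi)<\e$. Then
\[
\int_Ee(u)\le C_\delta\big(\e\,\cF(A)+\e^{-\gamma}\big).
\]
\end{pro}

\begin{pf}
Let $\xi$ be $\delta$-regular and put $\varrho=\delta d(\xi)$. By \eqref{eq:growth} we have
$|\DHH u|\le M(1+\varrho^{-2}u)$ on $B_\varrho(\xi)$. The local boundedness and gradient estimates
then give
\begin{equation}\label{eq:interior}
e(u)(\xi)\le C\varrho^{-2}\Big(\varrho^{-Q}\int_{B_\varrho(\xi)}u+\varrho^2\Big)^2 .
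\end{equation}
In particular $e(u)\le C\e^{-\gamma}$ on $E\cap\{d\ge\e\}$.

Now let $r=2^{-k}\e$ with $k\ge1$, and let $E_r=E\cap\{r\le d<2r\}$. Choose a maximal
$r$-separated subset $\{\xi_i\}$ of $E_r$; it has at most $Cr^{-Q}$ elements. Let $\hat\xi_i$ be a
point of $\de\Om$ nearest to $\xi_i$, and put $a_i=\mu(B_{16r}(\hat\xi_i))$.

If $\xi\in E_r\cap B_r(\xi_i)$, then $B_\varrho(\xi)\subseteq B_{4r}(\hat\xi_i)$. So
\eqref{eq:interior} and \eqref{eq:hopf} imply
\[
\int_{E_r}e(u)\le C\sum_ir^{Q-2}\big(r^{2-Q}a_i+r^2\big)^2\le Cr^{2-Q}\sum_ia_i^2+Cr^2 .
\]
Take cut-off functions $0\le\chi_i\le1$ which equal $1$ on $B_{16r}(\hat\xi_i)$ and are supported
in $B_{17r}(\hat\xi_i)\subseteq A$. These balls have bounded overlap. For $g=\sum_ia_i\chi_i$,
Lemma \ref{l:hopf} gives
\[
\int g\,d\mu\ge\sum_ia_i^2,\qquad\int g^2\,d\sigma\le Cr^{Q-1}\sum_ia_i^2 .
\]
Hence $\sum_ia_i^2\le Cr^{Q-1}\cF(A)$, and therefore $\int_{E_r}e(u)\le Cr\cF(A)+Cr^2$. Summing
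over $k$ concludes the proof.
\end{pf}

\subsection{The a priori estimate}

\begin{pfn}{Theorem \ref{t:apriori}}
After increasing $M$, condition \eqref{eq:growth} holds. Since $p$ is subcritical, Moser's
iteration shows that $u$ is bounded, with a bound depending only on $\|\nh u\|_2$. It is thus
enough to bound $\mathcal E=\int_\Om e(u)$, which is finite.

Multiplying $\eta$ by a constant, we may assume $V_\eta\varphi\ge1$ on $\de\Om$. We have
$|F|+|\nabla_\xi F|\le C(1+s^{p+1})$, so Lemma \ref{l:rellich} gives
\[
\cF(\He^n)\le C(1+\mathcal E).
\]
By Lemma \ref{l:universal}, all points of $\Om$ are $\delta$-regular, with $\delta$ independent of
$u$. Proposition \ref{p:layer} with $E=\Om$ then yields
\[
\mathcal E\le C\e(1+\mathcal E)+C\e^{-\gamma}.
\]
Fixing $\e$ small, we obtain $\mathcal E\le C$.
\end{pfn}

\section{The problem in half-spaces}\label{s:half}

\subsection{Removing the bubbles}

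For $p=p_S$ not every point is regular. The next lemma shows that the other points can be ignored
in the Rellich inequality.

\begin{lem}\label{l:excision}
Let $\Om$ and $u$ be as at the beginning of Section \ref{s:apriori}, with $f=s^p$ and
$1<p\le p_S$. There is $\delta=\delta(n,p)>0$ with the following property. For every
$\eta\in C_0^\infty(\He^n)$ there is $\tilde\eta\in C_0^\infty(\He^n)$ such that
\begin{enumerate}
\item[(i)] $\tilde\eta=\eta$ near $\de\Om$, and
$\|\nh^2\tilde\eta\|_\infty\le C_n\|\nh^2\eta\|_\infty$;
\item[(ii)] every $\xi\in\Om$ with $\nh^2\tilde\eta(\xi)\ne0$ is $\delta$-regular and satisfies
$\dist(\xi,\supp\eta)\le d(\xi)/2$.
\end{enumerate}
\end{lem}

\begin{pf}
If $p<p_S$, take $\tilde\eta=\eta$ and use Lemma \ref{l:universal}.

Let $p=p_S$, and let $\cP=\{\xi_i\}$ and $\delta_0$ be given by Lemma \ref{l:peaks}. Put
$r_i=\delta_0d(\xi_i)/10$. The balls $B_{2r_i}(\xi_i)$ are pairwise disjoint and contained in
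$\Om$. If $\xi\in\Om$ lies in none of the balls $B_{r_i}(\xi_i)$, then
$\dist(\xi,\cP)\ge\delta_0d(\xi)/11$. By Lemma \ref{l:peaks}(a), such a point is $\delta$-regular
for some $\delta=\delta(n)$.

Only finitely many balls $B_{2r_i}(\xi_i)$ meet $\supp\eta$. Indeed, their centres lie in a
bounded set, on which $u$ is bounded. By Lemma \ref{l:peaks}(b) the centres stay away from
$\de\Om$, and by (c) they are uniformly separated.

For each of these balls, let $P_i$ be the affine function of $z$ having the same value and the
same horizontal gradient as $\eta$ at $\xi_i$. Then $\nh^2P_i=0$. By the stratified Taylor
inequality \cite{FS},
\[
|\eta-P_i|+r_i|\nh(\eta-P_i)|\le C_nr_i^2\|\nh^2\eta\|_\infty\qquad\text{on }B_{2r_i}(\xi_i).
\]
Let $\chi_i$ be obtained from a fixed cut-off function by translation and dilation, with
$\chi_i=1$ on $B_{r_i}(\xi_i)$ and support in $B_{2r_i}(\xi_i)$. Set
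\[
\tilde\eta=\eta-\sum_i\chi_i(\eta-P_i).
\]
Then (i) holds, and $\nh^2\tilde\eta=0$ on every ball $B_{r_i}(\xi_i)$. Finally,
$4r_i\le d(\xi)/2$ for $\xi\in B_{2r_i}(\xi_i)$. This gives (ii).
\end{pf}

\subsection{Proof of Theorem \ref{t:liouville}}

Suppose that $u\not\equiv0$, so that $u>0$ in $\Om=\Pi_q$. Testing the equation with
$\chi^2(u-\e)_+$ and letting $\e\to0$ shows that $\chi u\in S^1_0(\Om)$ for every cut-off function
$\chi$. Hence Section \ref{s:apriori} applies, with $\varphi=q(z)-t$.

By the assumption on $A_q$ and Lyapunov's theorem, there is a positive definite quadratic form $b$
with $\nabla b(z)\cdot A_qz\ge0$. Put $D_R=\{(z,t):b(z)<R\}$. We claim that
\begin{equation}\label{eq:univF}
\cF(D_1)\le C,\qquad\text{with $C$ independent of $u$.}
\end{equation}

If $\eta$ depends only on $z$ near $\de\Om$, then \eqref{eq:V} gives
\[
V_\eta\varphi=-\eta+\tfrac12\nabla\eta\cdot A_qz\qquad\text{on }\de\Om .
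\]
Let $1\le R<R'\le3$ and $s=R'-R$. Choose a smooth nonincreasing function $\chi$ with $\chi=1$ on
$(-\infty,R]$, $\chi=0$ on $[R+\frac s2,\infty)$ and $|\chi'|+|\chi''|\le Cs^{-2}$. Fix
$\chi_0\in C_0^\infty(\R)$ equal to $1$ near $0$, and set
\[
\eta=-\chi(b(z))\,\chi_0(\varphi).
\]
Then $V_\eta\varphi\ge\chi(b(z))$ on $\de\Om$, and $\|\nh^2\eta\|_\infty\le Cs^{-2}$. Lemma
\ref{l:rellich} shows, first of all, that $\cF(D_2)<\infty$.

Now let $R'\le2$, and apply Lemma \ref{l:rellich} to the Hamiltonian $\tilde\eta$ of Lemma
\ref{l:excision}. As $F$ does not depend on $\xi$, we get
\[
\cF(D_R)\le Cs^{-2}\int_Ee(u),\qquad E=\{\xi\in\Om:\nh^2\tilde\eta(\xi)\neq0\}.
\]
By Lemma \ref{l:excision}(ii), $E$ consists of $\delta$-regular points and lies in a fixed bounded
set. Moreover, if $\e\le cs$ with $c$ small, then $B_{10\e}(\xi)\subseteq D_{R'}$ whenever
$\xi\in E$ and $d(\xi)<\e$. Proposition \ref{p:layer} gives
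\[
\cF(D_R)\le Cs^{-2}\big(\e\,\cF(D_{R'})+\e^{-\gamma}\big).
\]
Taking $\e=c's^2$ with $c'$ small, we obtain
\[
\cF(D_R)\le\tfrac12\cF(D_{R'})+C(R'-R)^{-2-2\gamma}.
\]
Iterate this along $R_k=2-\vartheta^k$, where $\vartheta\in(0,1)$ satisfies
$\vartheta^{2+2\gamma}>\frac12$. Since $\cF(D_2)<\infty$, we arrive at \eqref{eq:univF}.

We apply \eqref{eq:univF} to the solutions $u_\la=\la^{2/(p-1)}u\circ\delta_\la$, with boundary
measures $\mu_\la$. Let $g\in C_0^\infty(\He^n)$ and $g_\la=g\circ\delta_\la$. For large $\la$, the
function $g_\la$ is supported in $D_1$. Since $d\sigma=|\nh\varphi|^2dz$, we have
\[
\int g_\la\,d\mu_\la=\la^{\frac2{p-1}+2-Q}\int g\,d\mu,\qquad
\int g_\la^2\,d\sigma=\la^{-Q}\int g^2\,d\sigma .
\]
Consequently
\[
\Big(\int g\,d\mu\Big)^2\le C\la^{Q-4-\frac4{p-1}}\int g^2\,d\sigma .
\]
For $p\le p_S$ the exponent is at most $-2$. Letting $\la\to\infty$ we find $\mu=0$. Since
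$f\ge0$, inequality \eqref{eq:hopf} now forces $u=0$ near $\de\Om$, a contradiction.
\hfill$\Box$

\subsection{Proof of Theorem \ref{t:vertical}}

We minimize in a symmetric class. As in \cite{FU}, the reduced problem is subcritical away from an
axis.

Write $z'=(z_2,\dots,z_n)$, $w=(x_1,z')\in\R^{2n-1}$ and $s=t-2x_1y_1$. Then $X_1s=0$ and
$Y_1s=-4x_1$. If $u=v(w,s)$ and $v$ is radial in $z'$, we obtain
\[
\DHH u=Lv:=\Delta_wv+a(w)\,\de_s^2v,\qquad a(w)=16x_1^2+4|z'|^2 .
\]
Let $H$ be the completion of the functions in $C_0^\infty(\{x_1>0\})$ which are radial in $z'$,
with respect to
\[
\|v\|^2=\int\big(|\nabla_wv|^2+a\,|\de_sv|^2\big)\,dw\,ds .
\]
Put $D=2n+1=Q-1$ and $m=p+1=\frac{2D}{D-2}$. Both $\|v\|$ and $\|v\|_m$ are invariant under
translations in $s$ and under $v\mapsto\la^{(D-2)/2}v(\la w,\la^2s)$.

Up to a null set, the half-space is the union of the cells
\[
G_{jk}=\{x_1>0,\ 2^j<|w|<2^{j+1},\ k4^j<s<(k+1)4^j\},\qquad j,k\in\mathbb Z .
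\]
They are all equivalent under these transformations. The Euclidean dimension of $G_{00}$ is
$2n<D$, so $H^1(G_{00})$ embeds compactly in $L^m(G_{00})$. Therefore
\[
\|v\|^2_{L^m(G_{jk})}\le C\int_{G_{jk}}\big(|\nabla_wv|^2+a|\de_sv|^2+|w|^{-2}v^2\big).
\]
We sum over the cells and use Hardy's inequality $\int x_1^{-2}v^2\le4\|v\|^2$. This gives
\[
\|v\|_m^m\le C\|v\|^2\sup_{j,k}\|v\|^{m-2}_{L^m(G_{jk})} .
\]
In particular $S=\inf\{\|v\|^2:v\in H,\ \|v\|_m=1\}$ is positive.

The same inequality shows that a minimizing sequence $v_j\ge0$, after dilations and translations,
is bounded away from zero in $L^m(G_{00})$. A subsequence then converges weakly in $H$ and almost
everywhere to some $v\ne0$. Let $\alpha=\|v\|_m^m$. By the Brezis--Lieb lemma,
\[
S=\|v\|^2+\lim\|v_j-v\|^2\ge S\big(\alpha^{2/m}+(1-\alpha)^{2/m}\big).
\]
Hence $\alpha=1$, and $v$ is a minimizer.

Averaging test functions over the rotations of $z'$, we see that a multiple of $v$, still called
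$v$, is a weak solution of $-Lv=v^p$. We have $v^{p-1}\in L^{D/2}$. The Brezis--Kato argument and
Moser's iteration, based on the Sobolev inequality just proved, give $v\in L^\infty$. Since $L$ is
elliptic in $\{x_1>0\}$, the function $v$ is smooth and positive there.

Finally let $M=\sup v^p$ and $\beta=(\sup v+M)x_1-\frac M2x_1^2$. On the strip $\{0<x_1<1\}$ we
have $-L\beta=M\ge-Lv$. There the set $\{v>\beta\}$ has finite measure, by Hardy's inequality. So
$(v-\beta)_+$ is an admissible test function on the strip, and it follows that $v\le\beta$. Thus
$u$ vanishes continuously on $\{x_1=0\}$.
\hfill$\Box$

\section{Proof of Theorem \ref{t:nodal}}

Let $p=p_S$, and let $V=V_\eta$ point out of $D$, so that $VK<0$ on $\{K=0\}$. Fix a ball $B$
containing $\ov D$ and $\supp\eta$. Multiply the equation by $Vu$ and integrate by parts. By
\eqref{eq:comm},
\[
\Big|\int(VK)\,u^{p+1}\Big|\le C\int_B\big(|\nh u|^2+|K|u^{p+1}\big).
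\]
By compactness, $-VK+C|K|\ge c>0$ on $\ov B$ when $C$ is large. Hence
\begin{equation}\label{eq:nodal1}
\int_Bu^{p+1}\le C\int_B\big(|\nh u|^2+|K|u^{p+1}\big).
\end{equation}

Next we test the equation with $\chi^\gamma u$, where $\chi$ is a cut-off function equal to $1$ on
$B$ and $\gamma=2(p+1)/(p-1)$. We have $K\le-c$ on $\supp\nabla\chi$. So Young's inequality
$\chi^{\gamma-2}u^2\le\e\chi^\gamma u^{p+1}+C_\e$ allows us to absorb the terms containing
$\nh\chi$. We obtain
\begin{equation}\label{eq:nodal2}
\int_B\big(|\nh u|^2+|K|u^{p+1}\big)\le C\Big(1+\int K_+u^{p+1}\Big).
\end{equation}
The last integral is at most $\delta\int_Bu^{p+1}+C\int_{\{K\ge\delta\}}u^{p+1}$. For $\delta$
small, \eqref{eq:nodal1} and \eqref{eq:nodal2} therefore give
\[
\int_Bu^{p+1}\le C\Big(1+\int_{\{K\ge\delta\}}u^{p+1}\Big).
\]

Thus the family is bounded in $L^{p+1}(B)$. On a sufficiently thin neighbourhood of $\de D$, the
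potentials $Ku^{p-1}$ are then uniformly small in $L^{Q/2}$. The Brezis--Kato argument gives a
local bound in $L^r$ for some $r>p+1$. Moser's iteration then gives a bound in $L^\infty$ on a
smaller neighbourhood.
\hfill$\Box$

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{equation}{0}
\setcounter{thm}{0}

We first justify the first item of Remark \ref{r:examples}.

\begin{lem}\label{l:convex}
A smooth bounded domain $\Om\subset\He^n$ which is convex in the Euclidean sense is contact convex.
\end{lem}

\begin{pf}
For $\xi_0=(x_0,y_0,t_0)$ let $\theta(\xi_0)=(-2y_0,2x_0,1)\in\R^{2n+1}$. The affine function
$\ell_{\xi_0}(\xi)=\theta(\xi_0)\cdot(\xi-\xi_0)$ is the last coordinate of $\xi_0^{-1}\circ\xi$.
The vector field $\ell_{\xi_0}(\xi)(\xi-\xi_0)$ is contact, with Hamiltonian $\ell_{\xi_0}^2$. For
$\xi_0=0$ this follows from \eqref{eq:V}. The general case follows because left translations are
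affine maps.

Let $\pi$ be the Euclidean projection onto $\ov\Om$. By Brouwer's theorem the maps
$\xi\mapsto\pi(\xi\pm\theta(\xi))$ have fixed points $\xi_\pm$. The functions
$\ell_\pm=\mp\ell_{\xi_\pm}$ are then nonnegative on $\ov\Om$. Hence $\xi_\pm\in\de\Om$, and
$N(\xi_\pm)$ is a positive multiple of $\pm\theta(\xi_\pm)$. In particular
$N(\xi_+)\ne N(\xi_-)$. Consider the contact field
\[
V(\xi)=\ell_+(\xi)(\xi-\xi_+)+\ell_-(\xi)(\xi-\xi_-).
\]
By convexity, both terms have a nonnegative normal component at every $\xi\in\de\Om$.

Suppose that the normal component of the first term vanishes at $\xi$. Then either the tangent
hyperplane at $\xi_+$ contains $\xi$, or the tangent hyperplane at $\xi$ contains $\xi_+$. In both
cases $N(\xi)=N(\xi_+)$, by uniqueness of supporting hyperplanes. The same holds for the second
term, with $\xi_-$. So the two components cannot both vanish, and $V\cdot N>0$. It remains to cut
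off the Hamiltonian away from $\ov\Om$.
\end{pf}

We now prove the interior estimates. They rest on the doubling lemma of \cite{PQS}, which we state
as follows. Let $\Gamma\subset\He^n$ be closed, let $G$ be relatively closed in
$\He^n\setminus\Gamma$, and let $\Lambda:G\to(0,\infty)$ be locally bounded. Suppose that
$\Lambda\dist(\cdot,\Gamma)>2k$ at some point of $G$. Then there is $\xi\in G$ where the same
inequality holds and such that $\Lambda\le2\Lambda(\xi)$ on $G\cap B_{k/\Lambda(\xi)}(\xi)$.

For a positive function $u$ we write
\[
\la(\xi)=u(\xi)^{-\frac{p-1}2},\qquad
u_\xi(\zeta)=u(\xi)^{-1}\,u\big(\xi\circ\delta_{\la(\xi)}\zeta\big).
\]

\begin{lem}\label{l:universal}
Let $1<p<p_S$. Assume either that $\Om$ and $f$ are as in Theorem \ref{t:apriori}, or that
$f=s^p$ and $\Om\ne\He^n$ is any open set. Then every positive, locally bounded solution of
$-\DHH u=f(\xi,u)$ in $\Om$ satisfies $u\le Cd^{-2/(p-1)}$, with $C$ independent of $u$.
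\end{lem}

\begin{pf}
Suppose not. The doubling lemma, with $\Lambda=1/\la$, gives solutions $u_j$ and points $\xi_j$
such that the functions $v_j=(u_j)_{\xi_j}$ are defined and uniformly bounded on $B_j$, with
$v_j(0)=1$. In the first case $\Om$ is bounded, so that $u_j(\xi_j)\to\infty$. By the interior
H\"older estimates, a subsequence of $v_j$ converges locally uniformly to a nonnegative entire
solution of $-\DHH v=cv^p$, with $c>0$ and $v(0)=1$. This solution is positive and smooth, which
contradicts (L1).
\end{pf}

The next lemma adapts to $\He^n$ the classical argument which separates blow-up points \cite{YL};
compare \cite{QTW}.

\begin{lem}\label{l:peaks}
Let $p=p_S$. There are $C>0$ and $\delta_0\in(0,1)$, depending only on $n$, with the following
property. If $u$ is a positive solution of $-\DHH u=u^p$ in an open set $\Om\neq\He^n$, then there
is a set $\cP\subset\Om$ such that
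\begin{enumerate}
\item[(a)] $u\le C\dist(\cdot,\cP\cup\de\Om)^{-n}$ in $\Om$;
\item[(b)] $u\ge d^{-n}$ on $\cP$;
\item[(c)] $\dist(\xi,\xi')\ge\delta_0d(\xi)$ for all distinct $\xi,\xi'\in\cP$.
\end{enumerate}
\end{lem}

\begin{pf}
The only critical point of $U$ is a nondegenerate maximum at $0$. Fix $\e_0>0$ so that every
function $\e_0$-close to $U$ in $C^2(\ov{B_1})$ has at most one critical point in $B_1$. Let $\cP$
be the set of critical points $\xi$ of $u$ such that
\[
d(\xi)\ge2\la(\xi),\qquad\|u_\xi-U\|_{C^2(\ov{B_1})}\le\e_0 .
\]
Then (b) holds. Distinct points $\xi,\xi'\in\cP$ satisfy $\dist(\xi,\xi')\ge\la(\xi)$, so $\cP$ is
discrete and closed in $\Om$.

Suppose that (a) fails. The doubling lemma gives $u_j$ and $\xi_j$ such that
$\dist(\xi_j,\cP_j\cup\de\Om_j)/\la(\xi_j)\to\infty$ and $(u_j)_{\xi_j}$ converges locally smoothly
to a positive entire solution. By (L2) the limit is a bubble. Its maximum point produces a point
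of $\cP_j$ at distance $O(\la(\xi_j))$ from $\xi_j$, a contradiction. We prove (c) in three steps.

\medskip\noindent{\bf Step 1: a Pohozaev condition.}
Let $Z=V_{2t}$ and $\dot v=Zv+nv$. If $v>0$ and $-\DHH v=cv^p$, then
$-\DHH\dot v=cpv^{p-1}\dot v$. Also $(p+1)v^p\dot v=\dive(v^{p+1}Z)$. Hence, for every cut-off
function $\chi$ equal to $1$ near $0$,
\[
\int\big(\dot v\,\nh v-v\,\nh\dot v\big)\cdot\nh\chi=c\,\frac{p-1}{p+1}\int v^{p+1}Z\chi .
\]
Now evaluate the left-hand side on $a\rho^{-2n}+k$, with $k$ harmonic near $\supp\chi$. The
corresponding $\dot v$ is $-na\rho^{-2n}+\dot k$, and $\dot k(0)=nk(0)$. By Green's formula the
result is a nonzero multiple of $a\,k(0)$. We conclude the following.
\begin{itemize}
\item[$(*)$] Let $v_j>0$ solve $-\DHH v_j=c_jv_j^p$ in a fixed neighbourhood of $0$, with
$c_j\to0$. If $v_j\to a\rho^{-2n}+k$ locally smoothly away from $0$, with $k$ harmonic, then
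$a\,k(0)=0$.
\end{itemize}

\noindent{\bf Step 2: an isolated blow-up point.}
Suppose that $0\in\cP_j$, that $\la_j=u_j(0)^{-1/n}\to0$, and that $u_j\le C\rho^{-n}$ in
$B_{1/4}$. The rescaled functions $(u_j)_0$ are locally bounded and have a critical point at $0$.
By (L2) they converge to $U$. Fix a nonnegative $\omega\in C_0^\infty(B_2\setminus\ov{B_1})$ of
integral one, and set
\[
w_j(r)=r^n\int u_j(\delta_r\zeta)\,\omega(\zeta)\,d\zeta .
\]
A computation shows that $\dot U$ has the sign of $1-\kappa^2\rho^4$. So, for each fixed $R>3n$
and all large $j$, we have $w_j'<0$ on $[3n\la_j,R\la_j]$ and $w_j(R\la_j)\le CR^{-n}$. Let
$r_j\le\frac18$ be maximal such that $w_j'<0$ on $[3n\la_j,r_j)$. Then $w_j(r_j)\to0$.

We claim that $\liminf r_j>0$. Otherwise, along a subsequence, $r_j\to0$ and $w_j'(r_j)=0$. The
functions $v_j=r_j^n\,u_j\circ\delta_{r_j}/w_j(r_j)$ solve
\[
-\DHH v_j=w_j(r_j)^{2/n}v_j^p .
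\]
Since $u_j\le C\rho^{-n}$, they satisfy Harnack's inequality uniformly on compact subsets of
$\He^n\setminus\{0\}$. So a subsequence converges there to a positive harmonic function. By the
theorems of B\^ocher and Liouville, the limit is $a\rho^{-2n}+b$ with $a,b\ge0$. The condition
$w_j'(r_j)=0$ forces both $a$ and $b$ to be positive, which contradicts $(*)$.

Thus there is $r_0>0$ such that, for large $j$,
\begin{equation}\label{eq:simple}
w_j\ \text{is decreasing on }[3n\la_j,r_0],\qquad w_j(r_0)\to0 .
\end{equation}

\noindent{\bf Step 3: separation.}
For $\xi\in\cP$ let $\tau(\xi)$ be the distance from $\xi$ to the other points of $\cP$. Suppose
that (c) fails for every $\delta_0$. Apply the doubling lemma on $\cP$ with $\Lambda=1/\tau$, then
translate and rescale. We obtain solutions $u_j$ on balls exhausting $\He^n$ such that
$0\in\cP_j$, $\tau(0)=1$, and $\tau\ge\frac12$ on $\cP_j\cap B_j$.

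Along a subsequence, $\cP_j$ converges locally to a discrete set $\cP_\infty$ which contains $0$
and at least one other point. By (a), the $u_j$ are locally bounded off $\cP_\infty$. Passing to a
further subsequence, the values of $u_j$ at the points of $\cP_j$ approaching a given
$\zeta\in\cP_\infty$ either stay bounded or tend to infinity. They are bounded below by a positive
constant, since $\la\le\tau$ on $\cP_j$. If they stay bounded, then $u_j$ is bounded near $\zeta$,
by (a) and the definition of $\cP_j$.

If they stay bounded for every $\zeta$, then $u_j$ converges to a positive entire solution with two
critical points. This contradicts (L2). So Step 2 applies at some point of $\cP_\infty$. By
\eqref{eq:simple} and Harnack's inequality, $u_j\to0$ locally uniformly off $\cP_\infty$. Again by
Harnack's inequality, the values must then tend to infinity at every $\zeta\in\cP_\infty$. Hence
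Step 2 applies at each of these points.

Fix $\zeta_*\notin\cP_\infty$. Along a subsequence, $u_j/u_j(\zeta_*)$ converges to a positive
harmonic function $v$ on $\He^n\setminus\cP_\infty$. Near each $\zeta\in\cP_\infty$, B\^ocher's
theorem gives
\[
v=a_\zeta\dist(\cdot,\zeta)^{-2n}+k_\zeta,\qquad k_\zeta\ \text{harmonic}.
\]
The monotonicity in \eqref{eq:simple} shows that $a_\zeta>0$. So $k_0(0)=0$, by $(*)$. On the other
hand, $k_0=v-a_0\rho^{-2n}$ is superharmonic in $\He^n$, has nonnegative lower limit at infinity,
and has a pole. By the minimum principle $k_0(0)>0$. This contradiction proves (c).
\end{pf}

\end{document}
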